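\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{defi}[assumption]{Definition}
\theoremstyle{plain}
\newtheorem{lemma}[assumption]{Lemma}
\newtheorem{coro}[assumption]{Corollary}
\newtheorem{theorem}[assumption]{Theorem}
\newtheorem{proposition}[assumption]{Proposition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qbar}{\overline{\Q}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\ad}{\mathrm{ad}^0}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\D}{\mathbf D}
\newcommand{\cl}{\mathcal}
\newcommand{\fr}{\mathfrak}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}

\title{Non-vanishing of $\cl L$-invariants of elliptic and Hilbert modular forms in almost all weights}
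\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field of degree $d$, and let $p$ be an odd prime which splits completely in $F$. We regard Hecke eigenvalues as elements of $\Qbar$, so that the weights of a Hilbert modular form are indexed by the primes above $p$. Fix one such prime $\fr p$, an ideal $\fr n$ prime to $p$, and an even integer $k_{\fr q}\geq2$ for each of the other primes $\fr q\mid p$.

For even $k\geq4$, let $\cl S_k$ be the set of newforms with trivial central character, of weight $k$ at $\fr p$ and $k_{\fr q}$ at each $\fr q$, whose level divides $\fr np$ and is divisible by $\fr p$. When $F=\Q$ these are the newforms of weight $k$ on the groups $\Gamma_0(Mp)$ with $M\mid\fr n$. The Galois representation of $f\in\cl S_k$ is semistable and not crystalline at $\fr p$, so it has a Fontaine--Mazur invariant $\cl L(f)\in\Qbar$.

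This invariant governs the exceptional zeros of Mazur, Tate and Teitelbaum \cite{MTT}. Greenberg and Stevens \cite{GS} proved their formula for elliptic curves over $\Q$ by differentiating in the weight. Balasubramanyam and Longo \cite{BL} constructed several variable $p$-adic $L$-functions in order to do the same over totally real fields, and asked what the non-parallel weight derivatives measure. Both questions now have answers. The derivative at an exceptional zero is $\cl L(f)$ times a complex central value \cite{St,Mo,Sp,BDJ}. The logarithmic derivative of the $U_{\fr p}$-eigenvalue with respect to the weight at $\fr p$ is $-\cl L(f)/2$ \cite{Co1}.

These formulas determine the order of the zero only if $\cl L(f)\neq0$. This is conjectured always to hold; see \cite{MTT,Gr}. For elliptic curves it is the transcendence theorem of Barr\'e-Sirieix, Diaz, Gramain and Philibert \cite{BDGP}. In higher weight there is no Tate period, and no transcendence argument is known. The aim of this paper is to prove the conjecture for \emph{all} the forms in $\cl S_k$, for almost every $k$. The results that we quote require the following restriction.

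\begin{assumption}\label{ass}
Either $F=\Q$, or $d$ is even and $p\geq5$.
\end{assumption}

\begin{theorem}\label{main}
Let $c\in\Qbar$.
\begin{enumerate}
\item The number of $f\in\cl S_k$ with $\cl L(f)=c$ is bounded independently of $k$.
\item The set of weights $k$ for which some $f\in\cl S_k$ has $\cl L(f)=c$ has natural density zero.
\end{enumerate}
In particular, outside a set of weights of density zero, $\cl L(f)\neq0$ for every $f\in\cl S_k$.
\end{theorem}

No condition is imposed on the tame level or on the residual representations. The exceptional zero formula then gives the following consequence.

\begin{coro}\label{cor}
Let $F=\Q$ and let $k$ lie outside a set of density zero. Let $f\in\cl S_k$, and let $\eta$ be a Dirichlet character of conductor prime to $\fr np$ with $\eta(p)a_p(f)=p^{k/2-1}$. Then the exceptional zero of $L_p(f,\eta,s)$ at $s=k/2$ is simple if and only if $L(f,\eta^{-1},k/2)\neq0$.
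\end{coro}

The closest earlier work is that of An \cite{An}, who determines the distribution of the valuations of $\cl L$-invariants for $F=\Q$, under genericity hypotheses on the residual representation. This gives non-vanishing for most such forms in each large weight, but leaves room for exceptions in every weight. As far as we know, non-vanishing on the whole of $\cl S_k$ was not known for infinitely many $k$ at any level.

The proof has a local and a global part. Write $k=2m+2$ and $H_m=1+\frac12+\dots+\frac1m$, and let $V_{m,L}$ be the self-dual semistable representation of weight $k$ and invariant $L$. In \S\ref{sec3} we compute its $\varphi$-module over the Robba ring by means of Legendre functions. The Frobenius matrix turns out to be a locally analytic function of the two variables
\[
m\qquad\text{and}\qquad L-2\,\frac{p+1}{p-1}\,H_m .
\]
The $p$-adic position of $m$ is given by its last digits in base $p$, whereas the dominant part of $H_m$ is given by its first digits. We deduce that, for fixed $L$, an analytic curve of Galois representations contains few of the $V_{m,L}$.

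Modular forms, however, lie on a surface of Galois representations. In \S\ref{sec4} we show that if the value $c$ occurs in two weights $k$ and $k+2a$, then the form of weight $k$ lies on a curve which depends only on $a$. This step uses the geometry of the eigencurve near the boundary of weight space.

Several ingredients have precedents. Harmonic sums occur in the reductions of $V_{m,L}$ in small weight computed by Breuil and M\'ezard \cite{BM}, and explicit modules for large $L$ are given in \cite{BLL}. The change of weight in \S\ref{sec4} is the one studied by Colmez \cite{Co2}. Lowering a dimension by comparing two return times is borrowed from work on the dynamical Mordell--Lang problem \cite{BGT}.

We do not prove the conjecture in every weight, and the density statement comes with no rate. Nor do we prove anything at primes of degree greater than one, where the question is open even for elliptic curves.

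\section{Galois representations and families of modular forms}

Throughout, $E$ is a sufficiently large finite extension of $\Q_p$, with ring of integers $\cl O_E$ and uniformizer $\varpi$, and $v(p)=1$. Let $G_p=\mathrm{Gal}(\Qbar/\Q_p)$. Let $\chi$ be the cyclotomic character, of Hodge--Tate weight $1$, and put $G_\infty=\ker\chi\subset G_p$ and $\Gamma=G_p/G_\infty$.

\subsection{Semistable representations}

For each choice of sign, consider the $(\varphi,N)$-module $D^\pm=Ee_1\oplus Ee_2$ with
\[
\varphi e_1=\pm p^{-1}e_1,\qquad\varphi e_2=\pm e_2,\qquad Ne_2=e_1,\qquad Ne_1=0 .
\]
For $m\geq1$ and $L\in E$, give it the filtration with jumps $-m-1$ and $m$ such that $\Fil^m=E(e_2+Le_1)$. This filtration is admissible. Let $V^\pm_{m,L}$ be the corresponding representation of $G_p$. It has determinant $\chi$ and Hodge--Tate weights $m+1$ and $-m$, and $D_\cris(V^\pm_{m,L})=Ee_1$.

\begin{lemma}\label{finite}
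Fix $m\geq1$ and a two-dimensional representation $V'$ of $G_p$. Then $\Hom_{G_\infty}(V^\pm_{m,L},V')\neq0$ for only finitely many $L$.
\end{lemma}

\begin{proof}
The only $N$-stable line in $D^\pm$ is $Ee_1$. Its slope is $-1$ and its filtration jump is $-m-1$, so it is not admissible. The same holds after extending the base field or the coefficients. Hence $V^\pm_{m,L}$ is absolutely irreducible on every open subgroup, and the Zariski closure of its image contains $\mathrm{SL}_2$. As $G_\infty$ contains all commutators, it acts absolutely irreducibly. So if $L$ and $L'$ both have the stated property, then $V^\pm_{m,L'}$ is a twist of $V^\pm_{m,L}$ by a character of $\Gamma$. Comparing determinants, the square of this character is trivial.
\end{proof}

\subsection{Families of $(\varphi,\Gamma)$-modules}

Let $\cl R$ be the Robba ring in the variable $T$, and let $t=\log(1+T)$. A representation $\rho$ of $G_p$ over an affinoid algebra has a $(\varphi,\Gamma)$-module $\D(\rho)$, which is compatible with base change \cite{BC,KPX}. With finite-dimensional coefficients we have $D_\cris(\rho)=\D(\rho)[1/t]^\Gamma$. The module $\D(V^\pm_{m,L})[1/t]$ depends only on $D^\pm$. Its endomorphisms are those of $D^\pm$, hence are scalars \cite{Be1,Be2}.

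\begin{lemma}\label{sections}
Let $\cl D$ be a $(\varphi,\Gamma)$-module over an affinoid $Y$.
\begin{enumerate}
\item The set of $y\in Y$ with $H^0(\cl D_y)\neq0$ is Zariski closed.
\item If $Y$ is a closed disc and this set is all of $Y$, then some element of $H^0(\cl D)$ is non-zero at the centre.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorem 4.4.5]{KPX}, the cohomology of $\cl D$ is computed, compatibly with base change, by a complex of finite projective modules in degrees $0,1,2$. This gives (1). In case (2) it shows that $H^0(\cl D)$ is a non-zero finite free module. If $s$ is the coordinate, then $H^0(\cl D)/s$ injects into $H^0(\cl D/s)$.
\end{proof}

\begin{defi}
Let $\rho$ be a deformation of $V^\pm_{m,L}$ over $E[\![s]\!]$. Let $\xi:\Z_p^\times\to1+sE[\![s]\!]$ be a character, viewed on $G_p$ through $\chi$, and let $\beta\in E[\![s]\!]^\times$. We say that $\rho$ has \emph{type} $(\xi,\beta)$ if, for every $j\geq1$, the module $D_\cris(\rho\otimes\xi^{-1}\bmod s^j)$ contains a lift of $e_1$ on which $\varphi$ acts by $\beta$.
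\end{defi}

\subsection{Global results}

Let $G$ be the Galois group of the maximal extension of $F$ unramified outside $\fr np\infty$, and identify $G_p$ with a decomposition group at $\fr p$. For $f\in\cl S_{2m+2}$, let $\rho_f$ be the associated representation of $G$, normalized to have determinant $\chi$. By local-global compatibility,
\[
\rho_f|_{G_p}\simeq V^\pm_{m,\cl L(f)} .
\]
This defines $\cl L(f)$ and the \emph{sign} of $f$. The opposite convention for $\cl L$ would only replace $c$ by $-c$ in Theorem \ref{main}.

Call a representation of $G$ \emph{allowed} if it has determinant $\chi$ and is semistable, with Hodge--Tate weights in $[1-k_{\fr q}/2,\,k_{\fr q}/2]$, at every $\fr q\mid p$ other than $\fr p$. We use three known results. The first applies because no $f\in\cl S_k$ has complex multiplication.

\begin{theorem}[Newton--Thorne \cite{NT}]\label{selmer}
For $f\in\cl S_k$, a class in $H^1(G,\ad\rho_f)$ which is de Rham at every prime above $p$ is zero.
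\end{theorem}

The statement in \cite{NT} is that $H^1_f(F,\ad\rho_f)=0$. The form above is equivalent, because the local components of $f$ are generic.

\begin{theorem}[Breuil, Pan]\label{banach}
There is an admissible unitary Banach representation $\cl H$ of $\GL_2(\Q_p)$, with a commuting action of the Hecke operators away from $\fr np$, with the following property. For every $k\geq4$ and $f\in\cl S_k$, and for $E$ large, the $f$-eigenspace of $\cl H_E$ contains an absolutely irreducible closed subrepresentation whose isomorphism class depends only on $\rho_f|_{G_p}$.
\end{theorem}

For $F=\Q$, take the completed cohomology with compact supports of modular curves. The subrepresentation is an unramified twist of Breuil's $B(k,\cl L)$ \cite{Br}. For $d$ even, take continuous automorphic forms on the definite quaternion algebra unramified at all finite places, with level $\fr np/\fr p$ and weights $k_{\fr q}$ away from $\fr p$. The Bernstein centre acts on the $f$-eigenspace through the trace of $\rho_f|_{G_p}$ \cite[\S3.5]{Pan}. Since $\rho_f|_{G_p}$ is irreducible, only one irreducible Banach representation has this property \cite{Pa}.

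Let $\cl W$ be the rigid space of characters of $\Z_p^\times$. We normalize weights so that weight $2m+2$ at $\fr p$ corresponds to the character $x^m$.

\begin{theorem}\label{eigen}
There is a closed analytic curve $\cl Z\subset\cl W\times\mathbb G_m$, with second coordinate $\alpha$, with the following properties.
\begin{enumerate}
\item Let $f\in\cl S_{2m+2}$. On a disc of characters $\xi$ around $1$ there are an analytic function $\alpha_f$ with $(x^m\xi,\alpha_f(\xi))\in\cl Z$, and a family of allowed representations which equals $\rho_f$ at $\xi=1$. The completion of this family at $\xi=1$, restricted to $G_p$, has type $(\xi,p^{-m-1}\alpha_f(\xi))$.
\item We have $v(\alpha)\geq0$ on $\cl Z$, and every irreducible component of $\cl Z$ contains a point with $v(\alpha)<1$.
\end{enumerate}
\end{theorem}

Here $\cl Z$ is the spectral curve of $U_{\fr p}$, with the other weights fixed; see \cite{CM} for $F=\Q$ and \cite{NJ} for $d$ even. Part (1) describes the Coleman family through $f$, whose slope $m$ is non-critical, together with Kisin's crystalline period \cite{Ki,KPX}.

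Part (2) follows from the integrality of $U_{\fr p}$ and the halo theorem. The latter is due to Liu, Wan and Xiao \cite{LWX}; the versions needed here are \cite{DY} for modular curves and \cite{NJ} for $d$ even. It says that over an annulus at the boundary of $\cl W$ the curve is a disjoint union of finite flat covers, and that on each of them $v(\alpha)$ tends to $0$ towards the boundary. Every irreducible component has Zariski open image in a component of $\cl W$, so it contains a component of one of these covers.

\subsection{Bounded multiplicity}

\begin{proposition}\label{bounded}
Part (1) of Theorem \ref{main} holds. Moreover, there is a finite extension $E/\Q_p$ over which $\rho_f$ is defined for every $k$ and every $f\in\cl S_k$ with $\cl L(f)=c$.
\end{proposition}

\begin{proof}
Fix $k$ and a sign, and suppose that $r$ forms in $\cl S_k$ have this sign and invariant $c$. Theorem \ref{banach} gives a single representation $\Pi$ and $r$ embeddings $\Pi\to\cl H_E$. They land in different Hecke eigenspaces, so they are linearly independent.

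Let $\cl H'\subset\cl H_E$ be the subspace on which the centre acts as it does on $\Pi$. Let $h$ be the dimension of the pro-$p$ Iwahori invariants in the reduction of $\cl H$. It is finite and independent of $k$, and the socle of the reduction of $\cl H'$ has length at most $h$.

We work in Pa\v{s}k\=unas's category of duals of locally admissible representations with fixed central character \cite[\S4]{Pa}. The dual of the unit ball of $\cl H'$ is a quotient of a sum of at most $h$ projective envelopes $P$ of simple objects. Let $\Pi^\vee$ be the dual of the unit ball of $\Pi$. By \cite[Lemma 4.15]{Pa}, the rank of each $\Hom(P,\Pi^\vee)$ is at most the length over $\overline{\mathbb F}_p$ of the reduction of $\Pi$. This length is at most $4$ \cite{CDP}. Hence $r\leq4h$.

The set of $f\in\cl S_k$ with $\cl L(f)=c$ is stable under $\mathrm{Gal}(\Qbar/\Q_p(c))$. So the eigenvalues of each such $f$ lie in an extension of $\Q_p(c)$ of degree at most $8h$, and there are finitely many such extensions. Finally, $\rho_f$ is odd, so it is defined over its field of traces.
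\end{proof}

\section{Interpolation of semistable representations}\label{sec3}

The result of this section is purely local.

\begin{theorem}\label{local}
Let $B$ be a closed disc around a point $s_0\in\Z_p$, with coordinate $\kappa$. Let $\rho:G_p\to\GL_2(\cl O(B))$ be continuous, and let $L\in E$. There are a neighbourhood $\Omega$ of $s_0$ in $\Z_p$ and a constant $\delta>0$ such that, for either sign,
\[
\#\{m\in\Z\cap\Omega:\ 1\leq m\leq K,\ \rho_m\simeq V^\pm_{m,L}\}=O(K^{1-\delta}).
\]
\end{theorem}

The proof is given in \S\ref{prooflocal}, after three preliminary steps.

\subsection{Legendre functions}

Put $w=(z+1)/(z-1)$ and $\partial=z\,d/dz=\frac12(1-w^2)\,d/dw$. For $m\geq1$, let $P=P_m(w)$ be the Legendre polynomial. Write twice the Legendre function of the second kind as $P\log z+S$, where $S$ is a polynomial of degree $m-1$ in $w$. We need the following classical facts:
\begin{gather}
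P=(z-1)^{-m}\sum_j\binom mj^2z^j,\qquad P\log z+S=O\big((z-1)^{m+1}\big),\label{pade}\\
P\,(\partial S+P)-S\,\partial P=1,\label{wronski}\\
(S/P)(z=0)=2H_m,\qquad(S/P)(z=\infty)=-2H_m .\label{harm}
\end{gather}
Here \eqref{wronski} is the Wronskian identity. The values \eqref{harm} follow from Christoffel's formula $S=-2\sum_{j=1}^mP_{j-1}(w)P_{m-j}(w)/j$.

Define two power series in $z$, with coefficients in $\Q[\kappa]$, by
\[
\Phi(\kappa,z)=(1-z)^{-\kappa}\sum_{j\geq0}\binom\kappa j^2z^j,\qquad
\Psi(\kappa,z)=\Phi(\kappa,z)\int_0^z\big(\Phi(\kappa,y)^{-2}-1\big)\frac{dy}y .
\]
Equation \eqref{wronski} says that $\partial(S/P)=P^{-2}-1$. Put $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. Then \eqref{pade} and \eqref{harm} give
\begin{equation}\label{expansions}
(P,S)=\begin{cases}
(-1)^m\big(\Phi(m,z),\,\Psi(m,z)\big)\,n(2H_m)&\text{if }|z|<1,\\[2pt]
\big(\Phi(m,1/z),\,-\Psi(m,1/z)\big)\,n(-2H_m)&\text{if }|z|>1.
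\end{cases}
\end{equation}

\begin{lemma}\label{converge}
For $s_0\in\Z_p$ and $r\geq0$, the series $\Phi$ and $\Psi$ are analytic in the region $v(\kappa-s_0)\geq r$, $v(z)>2p^{-r}$.
\end{lemma}

\begin{proof}
In each series, the coefficient of $z^j$ is a polynomial in $\kappa$ of degree at most $2j$, whose absolute value on $\Z_p$ is at most $\max(1,j)$. Expand it in the polynomials $\binom\kappa i$ with $i\leq2j$. By Amice's estimate, $v\binom\kappa i\geq-v(\lfloor i/p^r\rfloor!)\geq-ip^{-r}$ on the given disc.
\end{proof}

For a row vector $(g,h)$ of functions of $z$, set
\[
Y(g,h)=\mat gh{(z-1)\,\partial g}{(z-1)(\partial h+g)} .
\]
For constant $x$ we have $Y\big((g,h)\,n(x)\big)=Y(g,h)\,n(x)$. Define
\[
Y_0(\kappa,z)=Y\big(\Phi(\kappa,z),\Psi(\kappa,z)\big),\qquad
Y_\infty(\kappa,z)=Y\big(\Phi(\kappa,1/z),-\Psi(\kappa,1/z)\big).
\]
The matrices $Y(P,S)$, $Y_0$ and $Y_\infty$ all have determinant $z-1$.

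\subsection{The Frobenius matrix}

Let $X\in T+T^2\Z_p[\![T]\!]$ be the Lubin--Tate coordinate with $\varphi(X)=pX+X^p$, and put
\[
z=-X^{p-1}/p,\qquad\text{so that}\qquad\varphi(X)=X^p(1-1/z).
\]
The zeros of $z-1$ are simple, and they correspond to the primitive $p$-th roots of unity.

For an interval $I$, let $A(I)$ be the annulus $v(X^{p-1})\in I$. Fix rational numbers $1/p<r_1<r_2<1$ and set
\[
J=[r_1,r_2],\qquad I=[r_1,pr_2].
\]
Then $|z|>1$ on $A(J)$ and $|z|<1$ on $A(pJ)$, and Frobenius maps $A(J)$ onto $A(pJ)$. Both annuli lie in $A(I)$, where the only zeros of $t$ are those of $z-1$.

An invertible matrix $M$ on $A(J)$ defines a $\varphi$-module on $A((0,pr_2])$, hence over $\cl R$. One takes the free module on $A(I)$ with basis $b$, written as a column, and glues its Frobenius pull-backs by the rule $\varphi(b)=Mb$. Define
\begin{equation}\label{M}
M(\kappa,\Lambda)=Y_0(\kappa,\varphi(z))\,
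\mat1{\Lambda+\frac{p-1}p\log(1-1/z)}0{1/p}\,Y_\infty(\kappa,z)^{-1}.
\end{equation}
By Lemma \ref{converge}, both $M$ and $M^{-1}$ are analytic on $A(J)$ for $\kappa$ in a small disc around any point of $\Z_p$. Both are polynomials of degree one in $\Lambda$.

\begin{proposition}\label{frobenius}
As a $\varphi$-module over $\cl R$, the module $\D(V^\pm_{m,L})$ is defined by the matrix $\pm(-1)^mM(m,\Lambda_m(L))$, where
\[
\Lambda_m(L)=\frac{2(p+1)H_m-(p-1)L}p .
\]
\end{proposition}

\begin{proof}
Changing the sign multiplies $\varphi$ by $-1$, so we treat $V=V^+_{m,L}$. Put $\ell=(p-1)\log X$. With the normalizations $\log p=0$ and $N(\log T)=-p/(p-1)$, we have
\[
N\ell=-p,\qquad\varphi(\ell)=p\ell+(p-1)\log(1-1/z).
\]
By \cite{Be2}, $\D(V)[1/t]=(\cl R[1/t,\ell]\otimes D^+)^{N=0}$. Near the boundary, a section lies in $\D(V)$ at the primitive $p^n$-th roots of unity if and only if its image under $\iota_n=\varphi^{-n}$ lies in $\Fil^0(\Q_p(\mu_{p^n})((t))\otimes D^+)$.

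A basis of $\D(V)[1/t]$ is given by $e'=e_1/p$ and $e=e_2+\ell e'$. It satisfies
\begin{equation}\label{phie}
\varphi\binom e{e'}=\mat1{\frac{p-1}p\log(1-1/z)}0{1/p}\binom e{e'} .
\end{equation}
Under $\iota_1$, the function $z-1$ becomes a uniformizer and $\ell$ becomes the usual series $\log z$. Thus
\[
\iota_1(ge+he')=g\,(e_2+Le_1)+\big(h+g(\log z-L)\big)e_1 .
\]
This lies in $\Fil^0$ if and only if
\begin{equation}\label{lattice}
g=O\big((z-1)^{-m}\big),\qquad h+g(\log z-L)=O\big((z-1)^{m+1}\big).
\end{equation}

Define
\[
b=Y(P,S)\,n(L)\binom e{e'} .
\]
The first row $(P,S+LP)$ of the matrix satisfies \eqref{lattice} by \eqref{pade}. So does the second row, for which the two expressions in \eqref{lattice} are $(z-1)\partial P$ and $(z-1)\partial(P\log z+S)$. The determinant is $z-1$. Its order is $1=-m+(m+1)$, so the two rows form a basis of the lattice \eqref{lattice}.

Since $\iota_{n+1}\varphi^n=\iota_1$, the column $\varphi^n(b)$ is a basis of $\D(V)$ on $A(p^{-n}I)$ for all large $n$. It remains to express $\varphi(b)$ in terms of $b$ on $A(J)$. There $|z|>1$ and $|\varphi(z)|<1$, so \eqref{expansions} gives
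\[
b=Y_\infty(m,z)\,n(L-2H_m)\binom e{e'},\qquad
\varphi(b)=(-1)^mY_0(m,\varphi(z))\,n(L+2H_m)\,\varphi\binom e{e'} .
\]
Substituting \eqref{phie}, we find $\varphi(b)=(-1)^mM(m,\Lambda)\,b$ with
\[
\Lambda=(L+2H_m)/p-(L-2H_m)=\Lambda_m(L).\qedhere
\]
\end{proof}

\subsection{A Fredholm determinant}

\begin{proposition}\label{fredholm}
Let $\rho$ be as in Theorem \ref{local}. After shrinking $B$ around $s_0$, there is a non-zero series $\Delta(\kappa,\Lambda)=\sum_j\Delta_j(\kappa)\Lambda^j$ with $\Delta_j\in\cl O(B)$ such that:
\begin{enumerate}
\item the Gauss valuations satisfy $v(\Delta_j)\geq\gamma j^2-C$ for some constants $\gamma>0$ and $C$;
\item $\Delta(m,\Lambda_m(L))=0$ whenever $m\geq1$ is an integer in $B$ with $\rho_m\simeq V^\pm_{m,L}$.
\end{enumerate}
\end{proposition}

\begin{proof}
It is enough to construct one series for $M$ and one for $-M$, and to multiply them. We treat $M$.

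Fix $n$ so large that $\D(\rho)$ and its Frobenius are defined on $A((0,p^{1-n}r_2])\times B$. Write $I'=p^{-n}I$ and $J'=p^{-n}J$. The fibre of $\D(\rho)$ at $s_0$ is free on $A(I')$. Lifting a basis and shrinking $B$, we obtain a basis on $A(I')\times B$. Let $M'$ be its Frobenius matrix on $A(J')\times B$, and put $M_n=\varphi^n(M)$.

\emph{The equation.} Let $\cl B$ be the Banach $\cl O(B)$-module of $2\times2$ matrices analytic on $A(I')\times B$. For $U\in\cl B$, define a matrix on $A(J')\times B$ by
\[
\cl T(U)=M_nU-\varphi(U)M' .
\]
At a point $(\kappa,\Lambda)$, the solutions of $\cl T(U)=0$ correspond to the morphisms of $\varphi$-modules over $\cl R$ from the module defined by $M(\kappa,\Lambda)$ to $\D(\rho_\kappa)$. Indeed, a solution extends outwards by Frobenius. Conversely, a morphism is a $\varphi$-invariant section of a module defined on $A((0,p^{1-n}r_2])$. It is therefore fixed by the left inverse $\psi$ of $\varphi$, and repeated application of $\psi$ extends it inwards to that whole annulus.

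\emph{A compact operator.} Denote by $[\ ]^+$ and $[\ ]^-$ the parts of a Laurent series in $X$ with non-negative and negative exponents. Set
\[
\cl K(U)=\big[M_n^{-1}\varphi(U)M'\big]^++\big[\psi(M_nUM'^{-1})\big]^- .
\]
The first bracket is computed on the outer boundary circle of $A(I')$, and the second on the inner one. Then $\cl K(U)\in\cl B$, and $\cl T(U)=0$ implies $\cl K(U)=U$.

The operator $\cl K$ depends only on the restrictions of $U$ to the circles $A(\{p^{1-n}r_1\})$ and $A(\{p^{-n}r_2\})$. Both lie in the interior of $A(I')$, so restriction reduces the norm of $X^j$ by a factor exponential in $|j|$. Hence
\begin{equation}\label{nuclear}
\cl K=\sum_{i\geq1}u_i\otimes\lambda_i,\qquad\|u_i\|\,\|\lambda_i\|=O(p^{-\gamma_0i}),
\end{equation}
with vectors $u_i$, linear forms $\lambda_i$ and a constant $\gamma_0>0$. Here we use the Gauss norm in $\Lambda$.

\emph{Non-degeneracy.} Choose an integer $m_0\geq1$ in $B$. By Proposition \ref{frobenius}, each $M(m_0,\Lambda)$ defines the $\varphi$-module of some $V^\pm_{m_0,L'}$, where $L'$ is an affine function of $\Lambda$. A non-zero morphism of \'etale $\varphi$-modules over $\cl R$ descends to the bounded Robba ring \cite{Ke}, and so gives a non-zero map of $G_\infty$-representations. By Lemma \ref{finite}, we can choose $\Lambda_0\in E$ such that $\cl T$ is injective at $(m_0,\Lambda_0)$.

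At this point, the kernel and cokernel of $1-\cl K$ have the same finite dimension. Choose a continuous $E$-linear map $\Theta$ of finite rank, with image a complement to the image of $1-\cl K$, such that $\Theta\cl T$ is injective on the kernel of $1-\cl K$. Then $1-\cl K+\Theta\cl T$ is injective, hence invertible, at $(m_0,\Lambda_0)$. Extend $\Theta$ linearly over $\cl O(B)$, put $\cl K'=\cl K-\Theta\cl T$, and let
\[
\Delta=\det(1-\cl K')=\sum_{i\geq0}(-1)^i\,\mathrm{tr}\textstyle\bigwedge^i\cl K'
\]
be the Fredholm determinant \cite{Se}. It is non-zero at $(m_0,\Lambda_0)$. It vanishes wherever $\cl T$ has a kernel, which gives (2) by Proposition \ref{frobenius}.

The operator $\cl K'$ has degree at most one in $\Lambda$, and it also has an expansion \eqref{nuclear}. The trace of $\bigwedge^i\cl K'$ is the sum of the principal $i\times i$ minors of the matrix $(\lambda_a(u_b))$. It is therefore a polynomial of degree at most $i$ in $\Lambda$, of valuation at least $\gamma_0i^2/2-O(i)$. This gives (1).
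\end{proof}

\subsection{Proof of Theorem \ref{local}}\label{prooflocal}

We need two counting lemmas. The first is a case of a theorem of Oesterl\'e \cite{Oe}. The second uses the standard recursion for harmonic numbers in base $p$; compare \cite{Sa}.

For a non-zero $g\in E\langle x,u\rangle$, let $\deg g$ be the total degree of the reduction of $g$ after scaling it to have Gauss norm $1$.

\begin{lemma}\label{classes}
The zeros of $g$ in $\Z_p^2$ lie in at most $p^j\deg g$ classes modulo $p^j$.
\end{lemma}

\begin{proof}
If $\deg g=0$ there are no zeros, and this settles the case $j=0$. For $a\in\{0,\dots,p-1\}^2$, let $\mu_a$ be the multiplicity of the reduction of $g$ at $a$. The Taylor expansion at $a$ shows that $\deg g(a+p\,\cdot)\leq\mu_a$. The Schwartz--Zippel lemma with multiplicities gives $\sum_a\mu_a\leq p\deg g$. The result follows by induction on $j$.
\end{proof}

\begin{lemma}\label{digits}
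For $p^n\leq m<p^{n+1}$ we have $p^nH_m\in\Z_p$. If $j\leq n+1$ and the class of $p^nH_m$ modulo $p^j$ is given, there are at most $((p+1)/2)^j$ possibilities for the first $j$ digits of $m$ in base $p$.
\end{lemma}

\begin{proof}
Let $m_i=\lfloor m/p^{n+1-i}\rfloor$ be the number formed by the first $i$ digits. Let $H^*(x)$ be the sum of $1/a$ over the integers $1\leq a\leq x$ prime to $p$. Grouping the terms of $H_m$ by valuation gives
\[
p^nH_m=\sum_{i=1}^{n+1}p^{i-1}H^*(m_i).
\]
So for $i\leq j$, once $m_{i-1}$ is known, the class of $H^*(m_i)$ modulo $p$ is determined. Two consecutive values of the $i$-th digit give values of $H^*(m_i)$ which differ by a unit. Hence at most $(p+1)/2$ digits are possible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Take $\Delta$ as in Proposition \ref{fredholm}, with $B$ given by $v(\kappa-s_0)\geq r$. Put $\Omega=s_0+p^{r+1}\Z_p$ and
\[
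g_n(x,u)=\Delta\Big(s_0+p^{r+1}x,\ \frac{2(p+1)p^{-n}u-(p-1)L}p\Big).
\]
After adjusting $\gamma$ and $C$, the coefficient of $x^iu^j$ in $g_n$ has valuation at least $i+\gamma j^2-nj-C$. The least valuation of a coefficient of $g_n$ is at most that for $g_0$. Only terms with $j=O(n)$ and $i=O(n^2)$ can attain this minimum, so $\deg g_n=O(n^2)$.

Suppose that $m\in\Omega$, $p^n\leq m<p^{n+1}$ and $\rho_m\simeq V^\pm_{m,L}$. Then
\[
\big((m-s_0)/p^{r+1},\ p^nH_m\big)\in\Z_p^2
\]
is a zero of $g_n$. Take $j=\lfloor n/2\rfloor$. By Lemma \ref{classes}, these zeros lie in $O(n^2p^j)$ classes modulo $p^j$.

Fix one class. Its first coordinate determines the last $j$ digits of $m$. By Lemma \ref{digits}, its second coordinate leaves at most $(2p/3)^j$ choices for the first $j$ digits. At most two digits remain. The number of such $m$ is therefore
\[
O\big(n^2p^n(2/3)^{n/2}\big),
\]
and summing over $n$ proves the theorem.
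\end{proof}

\section{Non-vanishing of $\cl L$-invariants}\label{sec4}

\subsection{The deformation space}

Fix $c$, and a field $E$ as in Proposition \ref{bounded}. There are finitely many continuous homomorphisms $G\to\GL_2(\cl O_E/\varpi)$. For each of them, consider the generic fibre of the framed deformation ring, and in it the affinoid where a set of generators of the maximal ideal has absolute value at most $|\varpi|$. Being allowed is a closed condition \cite{BC}. Let $\fr X$ be the disjoint union of the allowed loci in these affinoids. It is an affinoid, and $\fr X(E)$ is the set of allowed representations $G\to\GL_2(\cl O_E)$.

The group $\PGL_2$ acts freely at an absolutely irreducible point. So the germ of $\fr X$ at $\rho_f$ is the product of a smooth three-dimensional germ and a slice $\cl X_f$, which represents the allowed deformations of $\rho_f$. By Theorem \ref{selmer}, the tangent space of $\cl X_f$ injects into
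\[
H^1(G_p,\ad\rho_f)/H^1_g(G_p,\ad\rho_f).
\]
The numerator has dimension $3$, since $H^0$ and $H^2$ vanish. The denominator contains $H^1_f$, which has dimension $1$. Therefore
\begin{equation}\label{tangent}
\text{the tangent space of $\cl X_f$ has dimension at most $2$.}
\end{equation}

The next lemma is a version of an argument of Kisin \cite{Ki}.

\begin{lemma}\label{rigid}
Let $\rho',\rho''$ be two $E[\![s]\!]$-points of $\cl X_f$ whose restrictions to $G_p$ have types $(\xi,\beta')$ and $(\xi,\beta'')$, with the same $\xi$. Then $\rho'=\rho''$ and $\beta'=\beta''$.
\end{lemma}

\begin{proof}
Put $V=\rho_f|_{G_p}$. Suppose that $\rho''\equiv(1+s^jy)\rho'$ modulo $s^{j+1}$, where $j\geq1$ and the cocycle $y$ is a tangent vector of $\cl X_f$. Let $v'$ and $v''$ be the lifts of $e_1$ modulo $s^{j+1}$ given by the two types.

Since $D_\cris(V)$ is a line, the module $D_\cris(\rho'\otimes\xi^{-1}\bmod s^j)$ has length at most $j$. So it is generated by $v'$, and after scaling we may write $v''=v'+s^ju$ with $u\in B_\cris\otimes V$. The invariance of $v'$ and $v''$ gives
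\begin{equation}\label{cob}
y(\sigma)e_1=u-\sigma u\qquad(\sigma\in G_p).
\end{equation}

Cup product with $\log\chi$ identifies $H^1(G_p,B_\dR\otimes\ad V)$ with $D_\dR(\ad V)$, and it identifies the cohomology of $B_\dR^+\otimes\ad V$ with $\Fil^0$ \cite[II.1.2.3]{Ka}. The image of $y$ is thus an endomorphism of $D_\dR(V)$ of trace zero which preserves the Hodge line. By \eqref{cob} it kills $e_1$, which spans a complement to that line. So it is zero.

Hence $y$ is de Rham at $\fr p$, and $y=0$ by Theorem \ref{selmer}. By induction $\rho'=\rho''$. Finally $\beta'=\beta''$, because $v'$ and $v''$ generate the same free module.
\end{proof}

\subsection{Change of weight}

For $a\geq1$, let $Z_a\subset\fr X\times\fr X$ be the set of pairs $(\rho,\rho')$ such that
\[
\Hom_{\varphi,\Gamma}\big(\D(\rho|_{G_p}),\ t^{-a}\D(\rho'|_{G_p})\big)\neq0 .
\]
It is Zariski closed by Lemma \ref{sections}, and it is stable under conjugation of either member.

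\begin{proposition}\label{transverse}
Let $f\in\cl S_{2m+2}$ and $g\in\cl S_{2m+2a+2}$ have the same sign, and suppose that $\cl L(f)=\cl L(g)=c$. Then $(\rho_f,\rho_g)\in Z_a$, and $Z_a$ has dimension at most $7$ at this point.
\end{proposition}

\begin{proof}
Comparing the lattices \eqref{lattice} gives $\D(V^\pm_{m,c})\subset t^{-a}\D(V^\pm_{m+a,c})$. This proves the first assertion. Let $Z$ be the germ $Z_a\cap(\cl X_f\times\cl X_g)$. We must show that $\dim Z\leq1$, and in doing so we may enlarge $E$.

Consider an analytic arc $(\rho,\rho')$ in $Z$, parametrized by a disc with coordinate $s$ and centred at $(\rho_f,\rho_g)$. Lemma \ref{sections} gives a morphism $\D(\rho)\to t^{-a}\D(\rho')$ over the disc which is non-zero at $s=0$. After inverting $t$, its value at $s=0$ is a non-zero scalar. So it induces isomorphisms
\[
\D(\rho\bmod s^j)[1/t]\simeq\D(\rho'\bmod s^j)[1/t]\qquad(j\geq1).
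\]
Consequently,
\begin{equation}\label{transfer}
\text{if $\rho$ has type $(\xi,\beta)$, then so does $\rho'$.}
\end{equation}

If $\rho$ is constant, it has type $(1,\pm p^{-1})$. By \eqref{transfer} and Lemma \ref{rigid}, $\rho'$ is then constant too. So the fibre of $Z\to\cl X_f$ over $\rho_f$ has dimension zero, and this map of germs is finite.

Suppose that $\dim Z\geq2$. By \eqref{tangent}, the germ $\cl X_f$ is smooth of dimension $2$, and the finite map $Z\to\cl X_f$ is surjective. We can therefore lift the family through $f$ of Theorem \ref{eigen}, after a finite base change $s\mapsto\xi_s$, to an arc $(\rho,\rho')$ in $Z$. By \eqref{transfer}, $\rho'$ has type
\[
\big(\xi_s,\ p^{-m-1}\alpha_f(\xi_s)\big).
\]
The pull-back along $s\mapsto\xi_s$ of the family through $g$ has type $(\xi_s,p^{-m-a-1}\alpha_g(\xi_s))$. Since $\xi_s$ is not constant, Lemma \ref{rigid} gives
\[
\alpha_g(\xi)=p^a\alpha_f(\xi)\qquad\text{for all $\xi$ near $1$.}
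\]

Let $\cl Z'$ be the image of $\cl Z$ under the automorphism $(\nu,\alpha)\mapsto(x^a\nu,p^a\alpha)$ of $\cl W\times\mathbb G_m$. The last identity says that $\cl Z$ and $\cl Z'$ share a germ of a curve. So they share an irreducible component. But $v(\alpha)\geq a\geq1$ everywhere on $\cl Z'$, and this contradicts Theorem \ref{eigen}(2).
\end{proof}

\subsection{Proof of the main theorem}

Part (1) of Theorem \ref{main} is Proposition \ref{bounded}. For part (2), fix a sign. Let $\cl E$ be the set of $m\geq1$ such that some $f\in\cl S_{2m+2}$ has this sign and $\cl L(f)=c$.

\begin{proposition}\label{pairs}
For every $a\geq1$, the set $\cl E_a=\{m\in\cl E:m+a\in\cl E\}$ has density zero.
\end{proposition}

\begin{proof}
We use the theory of subanalytic sets over $E$ \cite{DD,Cl}. Such sets are stable under Boolean operations and projections, and their dimension is additive in fibrations. The finite fibres of a subanalytic map have bounded cardinality, and a subanalytic surjection has a subanalytic section. A subanalytic function of one variable is locally analytic outside a finite set.

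Let $W\subset Z_a(E)$ be the set of pairs of absolutely irreducible representations at which the affinoid $Z_a$ has dimension at most $7$. It is subanalytic, of dimension at most $7$. Since $\cl O(\fr X\times\fr X)$ is Noetherian, finitely many traces
\[
\tau(\rho)=(\mathrm{tr}\,\rho(\sigma_1),\dots,\mathrm{tr}\,\rho(\sigma_l))
\]
determine $\mathrm{tr}\,\rho$ for $\rho\in\fr X(E)$. Every non-empty fibre of the map $(\rho,\rho')\mapsto\tau(\rho)$ on $W$ contains an open piece of an orbit of $\PGL_2\times\PGL_2$, of dimension $6$. So the image has dimension at most $1$.

The determinant of the Sen operator at $\fr p$ is an analytic function $\theta$ on $\fr X$. Its value at $\rho_f$, for $f\in\cl S_{2m+2}$, is $-m(m+1)$. The set
\[
C=\{(\kappa,\tau(\rho)):\ (\rho,\rho')\in W,\ \kappa\in\cl O_E,\ \theta(\rho)=-\kappa(\kappa+1)\}
\]
is subanalytic of dimension at most $1$. Away from finitely many values of $\kappa$, it is therefore a finite union of graphs of subanalytic functions of $\kappa$.

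Lift these functions to $\fr X(E)$ and extend them to $\cl O_E$ by a constant. We obtain a finite set $\Sigma$ and maps $\rho_1,\dots,\rho_r:\cl O_E\to\fr X(E)$ which are locally analytic outside $\Sigma$. By Proposition \ref{transverse}, for every $m\in\cl E_a$ outside $\Sigma$ there is an $i$ with
\[
\rho_i(m)|_{G_p}\simeq V^\pm_{m,c} .
\]

Near a point $s_0\in\Z_p$ outside $\Sigma$, each $\rho_i$ is given by convergent power series. So it defines a representation over a closed disc around $s_0$. By Theorem \ref{local}, the point $s_0$ has a neighbourhood which meets $\cl E_a$ in a set of density zero.

For each $j$, the complement in $\Z_p$ of the classes modulo $p^j$ which meet $\Sigma$ is compact. It is covered by finitely many of these neighbourhoods. Hence $\cl E_a$ has upper density at most $p^{-j}\#\Sigma$, and we let $j$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
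Let $A\geq1$. By Proposition \ref{pairs}, removing $\cl E_1\cup\dots\cup\cl E_A$ from $\cl E$ does not change its upper density. Any two of the remaining elements differ by more than $A$. So $\cl E$ has upper density at most $1/A$ for every $A$, and therefore has density zero. Applying this to both signs proves the theorem.
\end{proof}

\subsection{Exceptional zeros}

\begin{proof}[Proof of Corollary \ref{cor}]
The condition on $\eta(p)$ makes the interpolation factor vanish at $s=k/2$. The exceptional zero formula \cite{St,Or,Br} states that
\[
L_p'(f,\eta,k/2)=\cl L(f)\,L^{\mathrm{alg}}(f,\eta^{-1},k/2),
\]
where $L^{\mathrm{alg}}$ is the complex value multiplied by a non-zero normalizing factor. Apply Theorem \ref{main} with $c=0$. The excluded set of weights depends only on $\fr n$ and $p$.
\end{proof}

\end{document}
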